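\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\rcp}{\rho_{\mathrm{cp}}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\av}[1]{\big\langle #1\big\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

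\title[Hydrodynamic limit for hard spheres]{Hydrodynamic limit at all densities for Brownian hard spheres with vanishing jump noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Brownian hard spheres, hydrodynamic limit, singular-degenerate diffusion, phase transitions, jamming, virial theorem}
\subjclass[2020]{Primary: 60K35; Secondary: 82C22, 35K65}

\begin{abstract}
We study Brownian hard spheres in $\R^d$, $d\ge2$, under diffusive scaling at fixed volume fraction. The dynamics is perturbed by jumps of bounded range, whose rate tends to zero and may be almost as small as the inverse diameter of the system. We prove that the empirical density converges, for all times, to the unique solution of $\partial_t\rho=\Delta P(\rho)$, where $P$ is the exact equilibrium pressure of hard spheres. The jumps leave no trace in this equation. All densities below close packing are allowed, and nothing is assumed about phase transitions, decay of correlations or regularity of the solution. The dynamics without jumps is not covered.
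\end{abstract}
\maketitle

\section{Introduction}

We study $N=L^d$ spheres of unit diameter in $\R^d$, $d\ge2$, which diffuse and reflect off each other,
\begin{equation}\label{eq:sde}
dX^i_t=\sqrt2\,dB^i_t+\sum_{k\ne i}(X^i_t-X^k_t)\,dl^{ik}_t,\qquad |X^i_t-X^k_t|\ge1 .
\end{equation}
Here the $B^i$ are independent Brownian motions and $l^{ik}=l^{ki}$ is the collision local time (cf.\ \cite{ST86}). On the length scale $L$ and the time scale $L^2$ the density of spheres is expected to solve
\begin{equation}\label{eq:pde}
\partial_t\rho=\Delta P(\rho),\qquad \rho|_{t=0}=\rho_0,
\end{equation}
where $P$ is the thermodynamic pressure of the hard-sphere gas (cf.\ \cite[Part II]{S91}). This equation is singular at the close packing density $\rcp$, where $P$ diverges. It is degenerate on every interval of phase coexistence, and such an interval is expected at the freezing transition.

Our result is a derivation of \eqref{eq:pde} in every dimension $d\ge2$, at all densities and for all times, when a weak noise is added to \eqref{eq:sde}. Each sphere attempts jumps of bounded length at a rate of order $\gamma$, and a jump is suppressed if it would create an overlap. We let $\gamma\to0$, so that neither the equilibrium states nor the diffusion coefficient are affected. Every rate $\gamma=L^{-a}$ with $0<a<1$ is admissible. Vanishing perturbations of this kind were used by Olla, Varadhan and Yau \cite{OVY93} for Hamiltonian systems, and by Gon\c calves, Landim and Toninelli \cite{GLT09} for a lattice gas with blocked configurations. We do not settle the case $\gamma=0$.

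For $d=1$ the limit \eqref{eq:pde} was proved by Rost \cite{Ro84}, and the large deviations were obtained by Gavish, Nyquist and Peletier \cite{GNP19}. Both works contract the rods to points, which has no analogue for $d\ge2$. The general problem of deriving the continuum equation for particles of finite size is stated as open in \cite{GNP19}. For $d\ge2$, Bruna and Chapman \cite{BC12} computed the first correction to the heat equation at small volume fraction by matched asymptotics. We know of no published proof of \eqref{eq:pde} for hard spheres at a positive volume fraction in dimension $d\ge2$, with or without additional noise.

More is known for soft pair potentials. The case $d=1$ is due to Varadhan \cite{V91}. In higher dimensions the relative entropy method applies as long as the solution is classical and stays in the one-phase region \cite{OV91,BL99}. Uchiyama \cite{U00} obtained a general but conditional result, see the discussion in \cite{FLR20}. The recent work \cite{KP26} covers moderate interactions, where each particle has a diverging number of neighbours.

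The additional difficulty for hard spheres is jamming. The stress is carried by the collision local times, and an entropy bound gives no control on its concentration along chains of almost touching spheres. Such spheres could also form rigid walls which stop the flow while containing a negligible fraction of the particles. The jumps break these structures wherever there is free volume. They are, however, too slow to yield the two-block estimate of \cite{GPV88}, and they are ineffective where the pressure is very high.

We therefore work with the local activity given by Widom's insertion formula \cite{W63}, which can be controlled without any mixing assumption. In Section \ref{sec:reg} we use the jumps to show that large clusters of almost touching spheres have density $o(1/L)$ wherever the activity is bounded. This is too little to form a wall. The Brownian motions can then carry a sphere over macroscopic distances inside a moving cavity, which gives an $H^1$ type bound for the local pressure with a leading constant independent of $\gamma$. In Section \ref{sec:limit} we identify the current by integrating by parts along a vector field that vanishes in regions of high pressure and moves touching spheres together, in the spirit of Richthammer \cite{Ri07}. The local times never appear. We conclude by the monotonicity of \eqref{eq:pde} in $H^{-1}$, in the form used by Brezis and Crandall \cite{BC79}.

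\subsection{Notation}

A \emph{packing} is a subset of $\R^d$ whose points have mutual distances at least $1$, and $\rcp$ is the supremum of the number densities of packings. We let $\Omega_n$ be the set of $n$-point sets with all distances larger than $1$. Functions on $\Omega_n$ are identified with symmetric functions on an open subset of $(\R^d)^n$, and $\nabla_i$ is the gradient in the $i$-th point $x_i$. The measure $\lambda$ is $dx_1\cdots dx_n/n!$ on each $\Omega_n$. A point is \emph{free} for $\eta$ if its distance to $\eta$ exceeds $1$. Then
\begin{equation}\label{eq:mecke}
\int_{\Omega_n}\sum_{a\in\omega}F(a,\omega\setminus a)\,d\lambda(\omega)=\int_{\Omega_{n-1}}\int_{a\text{ free for }\eta}F(a,\eta)\,da\,d\lambda(\eta).
\end{equation}
We write $B_r=B(0,r)$. We fix an even, smooth probability density $\phi$ supported in $B_1$ and put $\phi_s=s^{-d}\phi(\cdot/s)$. The letters $c,C$ denote positive constants which do not depend on $L$, and $L$ is always assumed to be large.

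\section{The hydrodynamic limit\label{sec:main}}

For $u\in H^1(\Omega_N)$ and $a,b\in\R^d$ we set
\[
J(a,b)=\int_{\Omega_{N-1}}\one\{a,b\text{ free for }\eta\}\big(u(\eta\cup a)-u(\eta\cup b)\big)^2d\lambda(\eta)
\]
and
\[
\cD(u)=\int\sum_i|\nabla_iu|^2d\lambda,\qquad \cJ(u)=\frac12\iint_{|a-b|\le10}J(a,b)\,da\,db .
\]
The dynamics is the Markov process with Dirichlet form $\cE=\cD+\gamma\cJ$ on $L^2(\Omega_N,\lambda)$. Thus the spheres follow \eqref{eq:sde}, and each of them jumps at rate $\gamma\,db$ to the points $b$ within distance $10$ which are free for the other spheres. We let $f_t$ be the density at time $t$ with respect to $\lambda$, and we put
\[
\Ent(f)=\int f\log f\,d\lambda,\qquad \pi_t=\frac1N\sum_i\delta_{X^i_{L^2t}/L}.
\]
We fix $T>0$ and assume the following as $L\to\infty$.
\begin{enumerate}
\item[(J)] $\gamma=\gamma_L\to0$, and $L\gamma_L/(\log L)^k\to\infty$ for every $k$.
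\item[(I)] $\Ent(f_0)\le CN$, $E\int|x|\,d\pi_0\le C$, and $\pi_0\to\rho_0\,dx$ weakly in probability, for a deterministic $\rho_0$.
\end{enumerate}
The grand canonical pressure at activity $z\ge0$ is the limit, along cubes,
\[
p(z)=\lim_{\Lambda\uparrow\R^d}\frac{\log Z(\Lambda,z)}{|\Lambda|},\qquad Z(\Lambda,z)=\int_{\omega\subset\Lambda}z^{|\omega|}d\lambda(\omega).
\]
We set $P(0)=0$, and $P(\rho)=p(e^\mu)$ if $\rho$ is a subgradient of $\mu\mapsto p(e^\mu)$ at $\mu$. By Lemma \ref{lem:P} below, this defines a continuous, nondecreasing map of $[0,\rcp)$ onto $[0,\infty)$.

\begin{defn}\label{def:weak}
A weakly continuous map $\rho:[0,T]\to L^2(\R^d)$ is a weak solution to \eqref{eq:pde} if
\begin{enumerate}
\item $0\le\rho<\rcp$ a.e.\ on $(0,T)\times\R^d$, and $P(\rho)\in L^2(0,T;H^1(\R^d))$;
\item for all $\psi\in C_c^\infty(\R^d)$ and $t\in[0,T]$,
\[
\int\rho_t\psi\,dx=\int\rho_0\psi\,dx-\int_0^t\int\nabla P(\rho_s)\cdot\nabla\psi\,dx\,ds.
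\]
\end{enumerate}
\end{defn}

\begin{rem}
Assumption (I) does not require local equilibrium. It can be met for every compactly supported probability density with $\|\rho_0\|_\infty<\rcp$. Indeed, take a periodic packing of density larger than $\|\rho_0\|_\infty$ with minimal distance larger than $1$. Select $N$ of its points according to the profile $\rho_0(\cdot/L)$, and displace them independently and uniformly within balls of a small fixed radius.
\end{rem}

\begin{thm}\label{thm:main}
Let $d\ge2$ and assume \textup{(J)} and \textup{(I)}. Then \eqref{eq:pde} has a unique weak solution $\rho$. For every $t\in[0,T]$ and every bounded continuous $\psi$,
\[
\int\psi\,d\pi_t\to\int\psi\rho_t\,dx\quad\text{in probability as }L\to\infty.
\]
\end{thm}

The proof is completed in Section \ref{sec:proof}. It starts from the usual bound on the entropy production.

\begin{lem}\label{lem:entropy}
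We have $\int_0^{L^2T}\cE(\sqrt{f_t})\,dt\le CN$ and $\sup_{t\le T}E\int|x|\,d\pi_t\le C$.
\end{lem}

\begin{proof}
By truncation and lower semicontinuity we may assume that $f_0$ is bounded with compact support. Then $f_t$ has exponential tails, and all quantities below are finite. Suppose that moving one sphere by $h$ changes a function $g$ by at most $a|h|$. Then $\int g(f_t-f_0)\,d\lambda=-\int_0^t\cE(f_s,g)\,ds$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cs}
|\cD(f,g)|\le Ca\big(N\cD(\sqrt f)\big)^{1/2},\qquad|\cJ(f,g)|\le Ca\big(N\cJ(\sqrt f)\big)^{1/2}.
\end{equation}
Let $I(t)=\int_0^t\cE(\sqrt{f_s})\,ds$ and $g=\sum_i(1+|x_i/L|^2)^{1/2}$. For $t\le L^2T$ we obtain $\int gf_t\,d\lambda\le CN+C\sqrt{NI(t)}$. Since $\int e^{-g}d\lambda\le(CN)^N/N!\le e^{CN}$, Jensen's inequality yields $-\Ent(f_t)\le CN+\int gf_t\,d\lambda$. Hence
\[
4I(t)\le\Ent(f_0)-\Ent(f_t)\le CN+C\sqrt{NI(t)},
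\]
and both claims follow.
\end{proof}

From now on $\PP$ is the law of $(t,\omega)$, where $t$ is uniform in $[0,T]$ and, given $t$, the packing $\omega$ has density $f_{L^2t}$. We let $u$ be the square root of the marginal density of $\omega$, and $J$ always refers to this $u$. The symbol $\ve$ stands for any quantity, depending on $L$ and on fixed parameters only, which is $O((\log L)^{-k})$ for every $k$. By convexity, Lemma \ref{lem:entropy} and (J),
\begin{equation}\label{eq:forms}
L^{-d}\cD(u)\le C/L^2,\qquad L^{-d}\cJ(u)\le\ve/L .
\end{equation}
We use two intermediate scales,
\[
m=\lceil(\log L)^2\rceil,\qquad\ell=m^4.
\]
Powers of $\ell$ are absorbed by $\ve$, and $e^{-cm}\le\ve/L$. In particular, Lemma \ref{lem:long} in Appendix \ref{app:jumps} gives
\begin{equation}\label{eq:long}
L^{-d}\iint_{|a-b|\le20\ell}J(a,b)\,da\,db\le\ve/L .
\end{equation}
For a random field $F$ and an open ball $U\subset\R^d$ we write
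\[
\av F=L^{-d}\int_{LU}\E F(x)\,dx .
\]
Our estimates hold for every $U$, with constants depending on $U$. Shifts of $x$ by $O(L)$ are therefore harmless.

\section{Regularity of the local pressure\label{sec:reg}}

We fix a level $K\ge1$, on which all constants may depend. The local density, free volume and truncated pressure are
\[
n(x)=\sum_i\phi_\ell(x-x_i),\qquad v(x)=\int_{a\text{ free for }\omega}\phi_\ell(x-a)\,da,\qquad w(x)=p\Big(\frac{n(x)}{v(x)}\Big)\wedge K,
\]
with $w=K$ if $v=0$. The fields $n,v$ are bounded, and adding or removing a sphere changes them by at most $C\ell^{-d}$. Every point which is not free lies within distance $1$ of $\omega$, so
\begin{equation}\label{eq:nv}
1-v\le|B_1|\,n+C/\ell.
\end{equation}
Hence $n+v\ge c$. Since $w$ is a Lipschitz function of $n/(n+v)$, it follows that
\begin{gather}
|w(x)-w(x')|\le C\,|n(x)v(x')-n(x')v(x)|,\label{eq:wW}\\
|\nabla n|+|\nabla v|+|\nabla w|\le C/\ell,\qquad|\nabla_iw(x)|\le C\ell^{-d}\one\{|x-x_i|\le2\ell\}.\label{eq:lip}
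\end{gather}
There is also $v_0>0$ such that $w(x)<K$ implies $v(x)\ge5v_0$. We call $x$ \emph{porous} if $v(x)\ge4v_0$. By \eqref{eq:lip}, all points within distance $O(m)$ of $\{w<K\}$ are porous.

The aim of this section is the following two-block estimate.

\begin{prop}\label{prop:two}
For $1\le s\le L$ and $|h|\le s$,
\[
\av{\big(|w(x+h)-w(x)|-m^{-2}\big)_+^2}\le C(s/L)^2+\ve s/L .
\]
\end{prop}

\subsection{Clusters}

We first compare the packing near a porous point with a Poisson process. An event is increasing if it is preserved under adding points.

\begin{lem}\label{lem:dom}
There is $z_*$ with $p(z_*)>K$ and the following property. Let $C_1$ be a constant, let $Q=B(0,C_1m)$, and let $\Pi$ be the law of the Poisson process of intensity $z_*$ in $Q$. Then, uniformly over increasing events $\cA$,
\[
\av{\one\{x\text{ porous},\ (\omega-x)\cap Q\in\cA\}}\le C\,\Pi(\cA)+\ve/L .
\]
\end{lem}

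\begin{proof}
Fix $x$ and let $\cA'$ be the event on the left. Put $Q_x=x+Q$ and $S=B(x,\ell)\setminus Q_x$. Consider the auxiliary chain in which spheres jump from $Q_x$ to $S$ and from $S$ to $Q_x$ at rate $\ell^{-d}db$, provided that no overlap results. Its semigroup $\mathsf P_t$ is symmetric with respect to $\lambda$, and its Dirichlet form satisfies $\cE_x(u)\le\int_{Q_x}\int_SJ$. We integrate $u(\omega')^2\le2u(\omega)^2+2(u(\omega')-u(\omega))^2$ against $\one_{\cA'}(\omega')\mathsf P_m(\omega,d\omega')\,d\lambda(\omega)$ and obtain
\[
\PP(\cA')\le2\sup_\omega\mathsf P_m(\omega,\cA')+4m\,\cE_x(u).
\]
By \eqref{eq:long}, the last term has average at most $\ve/L$.

The total jump rate of the chain is at most $Cm^d$. Outside an event of probability $e^{-m}$ it makes at most $Cm^{d+1}$ jumps up to time $m$, and these change $v(x)$ by less than $v_0$. If $v(x)<3v_0$ initially, then $x$ is not porous at time $m$. Otherwise $v(x)\ge2v_0$ throughout.

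As long as $v(x)\ge2v_0$, the free volume in $S$ is at least $c_1\ell^d$, where $c_1=v_0/\|\phi\|_\infty$. Thus each sphere leaves $Q_x$ at rate at least $c_1$. Spheres arrive in $Q_x$ at rate at most $3^d\,db$. We can therefore couple the chain so that its restriction to $Q_x$ is contained in a process with independent births at rate $3^d\,db$ and deaths at rate $c_1$. At time $m$ that process consists of a Poisson process of intensity at most $3^d/c_1$ and of the surviving initial points. There are no survivors with probability at least $1-Cm^de^{-c_1m}$. Any $z_*\ge3^d/c_1$ with $p(z_*)>K$ is as required.
\end{proof}

We fix $\delta\in(0,\frac12)$ such that $z_*|B_{1+\delta}\setminus B_1|\le1/(2e)$. Two points are linked if their distance lies in $[1,1+\delta)$. The connected components are called \emph{clusters}, and $\kappa_i$ is the number of points in the cluster of $x_i$. Consider a point process whose $k$-point correlation function is at most $z_*^k$ for every $k$. Counting spanning trees by Cayley's formula, we find
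\begin{equation}\label{eq:cayley}
E\,\#\{x_i\in B:\kappa_i\ge k\}\le z_*|B|\,\frac{k^{k-2}}{(k-1)!}(2e)^{1-k}\le z_*|B|\,2^{1-k}.
\end{equation}
The existence of a connected set of $k$ points meeting $B_1$ is an increasing event, determined by the points in $B_{2k}$. Hence Lemma \ref{lem:dom} gives, for $k\le m+1$,
\begin{equation}\label{eq:tail}
L^{-d}\,\E\,\#\{x_i\in LU:\ w(x_i)<K,\ \kappa_i\ge k\}\le C2^{-k}+\ve/L .
\end{equation}

Let $k_0$ be a large integer and $M=60k_0/\delta$. A point $y$ is \emph{bad} if a cluster of at least $k_0$ points meets $B(y,3M)$, and \emph{good} otherwise. Being bad is an increasing event, determined by the points in $B(y,4M)$. Its Poisson probability is at most $CM^d2^{-k_0}$.

Let $\cA_m$ be the event that there is a self-avoiding path of $m$ sites in $M\Z^d$, with diagonal steps allowed, which starts at $0$ and has at least $m/2$ bad sites. Among any $m/2$ sites there are $m/(2\cdot17^d)$ whose balls $B(y,4M)$ are disjoint. We can thus fix $k_0$ so large that
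\begin{equation}\label{eq:peierls}
\Pi(\cA_m)\le3^{dm}2^m\big(CM^d2^{-k_0}\big)^{m/(2\cdot17^d)}\le e^{-m}.
\end{equation}

\subsection{Exchange of spheres}

Let $|x-x'|\ge3\ell$, and let $\cG$ be an event which does not depend on the spheres in $B(x,\ell)\cup B(x',\ell)$. We define $J_\cG$ like $J$, with the additional factor $\one_\cG(\eta)$, and put
\[
\cT_\cG(x,x')=\iint\phi_\ell(x-a)\,\phi_\ell(x'-b)\,J_\cG(a,b)\,da\,db.
\]
The next lemma is a variant of Chatterjee's concentration argument for exchangeable pairs \cite{C07}.

\begin{lem}\label{lem:stein}
We have $\E\,\one_\cG\big(|w(x)-w(x')|-Cm^{-3}\big)_+^2\le C\cT_\cG(x,x')+C2^{-m}$.
\end{lem}

\begin{proof}
Let $W=n(x)v(x')-n(x')v(x)$. On triples $(\eta,a,b)$ with $a,b$ free for $\eta$, consider the measure
\[
d\mathsf m=\one_\cG(\eta)\,\phi_\ell(x-a)\,\phi_\ell(x'-b)\,da\,db\,d\lambda(\eta).
\]
By \eqref{eq:mecke}, its images under $\eta\cup a$ and $\eta\cup b$ are $\one_\cG\,n(x)v(x')\,\lambda$ and $\one_\cG\,n(x')v(x)\,\lambda$. Both are bounded by $C\one_\cG\lambda$. We indicate evaluation at $\eta\cup a$ and $\eta\cup b$ by subscripts. Then $|W_a-W_b|\le\beta:=C\ell^{-d}$.

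For $r\ge0$ let $g=(W-r)_+$ and $F(r)=\E\one_\cG g^2$. We have
\begin{align*}
F(r)\le\E\one_\cG Wg&=\int(g_au_a^2-g_bu_b^2)\,d\mathsf m\\
&=\int(g_a-g_b)u_au_b\,d\mathsf m+\int(u_a-u_b)(g_au_a+g_bu_b)\,d\mathsf m .
\end{align*}
The difference $g_a-g_b$ is bounded by $\beta$, and it vanishes unless both $W_a$ and $W_b$ exceed $r-\beta$. Hence
\[
F(r)\le C\beta\,\PP(\cG,\,W>r-\beta)+C\sqrt{\cT_\cG\,F(r)}.
\]
Take $h=C'\sqrt\beta$ with $C'$ large. By Chebyshev's inequality, $F(r)\le\frac12F(r-h)+C\cT_\cG$ for $r\ge h$. Iterating gives $F(mh)\le C2^{-m}+C\cT_\cG$, and $mh\le Cm/\ell=Cm^{-3}$. The same argument applies to $-W$, and we conclude by \eqref{eq:wW}.
\end{proof}

Bounding $\cT_\cG$ by jumps alone would lose a factor $1/\gamma$. We avoid this by moving the sphere continuously for most of the way. Let $x'=x+se_1$ with $5\ell\le s\le L$, and consider the planar strip
\[
\Sigma=\{x+Mk_1e_1+Mk_2e_2:\ k_1,k_2\in\Z,\ 2\ell\le Mk_1\le s-2\ell,\ 1\le k_2\le m\}.
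\]
Let $\cG$ be the event that $\Sigma$ is crossed in direction $e_1$ by at least $m/2$ disjoint nearest-neighbour paths of good sites. Disjoint crossings are a classical tool for bounding the resistance of a random network, cf.\ \cite[Chapter 11]{K82}.

\begin{lem}\label{lem:transport}
For this event $\cG$ we have $\av{\cT_\cG(x,x+se_1)}\le C(s/L)^2+\ve/L$.
\end{lem}

\begin{proof}
Let $\eta\in\cG$. Since $|\Sigma|\le Csm$, we can choose at least $m/4$ disjoint good crossings of length at most $Cs$. We regard them as polygonal curves. For a point $y$ on such a curve, Lemma \ref{lem:cavity} in Appendix \ref{app:cavity} provides a deformation $\eta^{y,t}$, $t\in[0,1]$, of $\eta=\eta^{y,0}$, at the end of which $B(y,1)$ is free. Given a crossing from $y_0$ to $y_1$ and $\xi\in B_1$, we pass from $\eta\cup a$ to $\eta\cup b$ in five stages:
\begin{align*}
\eta\cup a&\ \to\ \eta^{y_0,1}\cup a\ \to\ \eta^{y_0,1}\cup(y_0+\xi)\\
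&\ \to\ \eta^{y_1,1}\cup(y_1+\xi)\ \to\ \eta^{y_1,1}\cup b\ \to\ \eta\cup b.
\end{align*}
In the first and last stage we vary $t$. The second and fourth are jumps of length at most $4\ell$. In the third we follow $\eta^{y,1}\cup(y+\xi)$ as $y$ runs through the crossing.

In the continuous stages only spheres in $B(y,3M)$ move, and they have bounded speed. The paths are translates of countably many Lipschitz curves, so $u$ is absolutely continuous along almost all of them. Put
\[
|\nabla u|_y^2=\sum_{x_i\in B(y,3M)}|\nabla_iu|^2,\qquad\cD_y=\int|\nabla u|_y^2\,d\lambda,
\]
so that $\int\cD_y\,dy=C\cD(u)$. The squared increment of $u$ in the third stage is at most
\[
Cs\int_{\text{crossing}}|\nabla u|_y^2\big(\eta^{y,1}\cup(y+\xi)\big)\,|dy| .
\]
We average over $\xi$ and over the chosen crossings, and integrate in $\eta$. By disjointness, Lemma \ref{lem:cavity}(iii) and \eqref{eq:mecke}, the contribution to $\cT_\cG$ is at most
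\[
\frac{Cs}m\int_{\text{edges of }\Sigma}\cD_y\,|dy| .
\]
The edges have total length at most $Csm$. By \eqref{eq:forms}, the average over $x$ is at most $C(s/L)^2$.

In the same way, the first two stages contribute at most
\[
\frac Cm\sum_{y_0}\Big(\cD_{y_0}+\int\int_{B(y_0,1)}\phi_\ell(x-a)J(a,a')\,da'\,da\Big),
\]
where $y_0$ runs through the first column of $\Sigma$. This has average at most $\ve/L$ by \eqref{eq:forms} and \eqref{eq:long}. The last two stages are symmetric.
\end{proof}

\subsection{Proof of Proposition \ref{prop:two}}

\begin{proof}
\textbf{Step 1:} Segments of bounded pressure

For $I=[x,x+se_1]$ with $\frac12\le s\le L$, let
\[
Y_I=\big(|w(x+se_1)-w(x)|-Cm^{-3}\big)_+\,\one\{w<K\text{ in the interior of }I\},
\]
with $C$ twice the constant in Lemma \ref{lem:stein}. We claim that
\begin{equation}\label{eq:Y}
\av{Y_I^2}\le C(s/L)^2+\ve s/L .
\end{equation}
If $s<5\ell$, we compare both endpoints with $x+10\ell e_1$. We use Lemma \ref{lem:stein} with the sure event, and then \eqref{eq:long}.

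Let $s\ge5\ell$. On $\cG$ we use Lemmas \ref{lem:stein} and \ref{lem:transport}. If $\cG$ fails, Menger's theorem gives fewer than $m/2$ sites which meet all good crossings. By planar duality, $\Sigma$ is then crossed in direction $e_2$ by a self-avoiding path, with diagonal steps allowed, containing fewer than $m/2$ good sites. Hence $\omega-y\in\cA_m$ for some $y\in\Sigma$. If moreover $Y_I\ne0$, then $y$ is porous. By Lemma \ref{lem:dom} and \eqref{eq:peierls}, this case contributes at most $K^2|\Sigma|\,\ve/L\le\ve s/L$.

\textbf{Step 2:} Chaining

Let $1\le s\le L$ and suppose, by symmetry, that $w(x)<w(x+se_1)$. We follow $I$ from $x$ to the first point where $w$ takes the value $w(x+se_1)$. In the interior of this segment $w<K$. The segment is a union of dyadic subintervals of $I$ of length at least $\frac12$, at most one from each generation $\nu$, and of a remainder of length at most $1$. By \eqref{eq:lip},
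\[
|w(x+se_1)-w(x)|\le Cm^{-3}\log L+\sum_\nu\max_{I'\text{ of generation }\nu}Y_{I'} .
\]
The first term is less than $m^{-2}/d$. By \eqref{eq:Y} and Minkowski's inequality, the root mean square of the second is at most
\[
\sum_\nu2^{\nu/2}\Big(C\Big(\frac{2^{-\nu}s}L\Big)^2+\ve\,\frac{2^{-\nu}s}L\Big)^{1/2}\le C\frac sL+\Big(\frac{\ve s}L\Big)^{1/2}.
\]
Increments over distances less than $1$ are smaller than $m^{-2}/d$ by \eqref{eq:lip}. The other coordinate directions are treated in the same way, and $h$ is a sum of $d$ coordinate vectors.
\end{proof}

\section{Identification of the limit\label{sec:limit}}

We keep $K,z_*,\delta$ as in Section \ref{sec:reg}. Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1+\delta/2]$ and to $0$ on $[1+\delta,\infty)$. Given a packing, we join each pair $x_i,x_k$ independently with probability $\chi(|x_i-x_k|)$. Let $\mathsf C_i$ be the component of $x_i$ in this random graph, and let $E'$ denote expectation over the graph. Note that $|\mathsf C_i|\le\kappa_i$. For $\kappa_i<\infty$ we define
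\[
\beta_{ik}=E'\frac{\one\{x_k\in\mathsf C_i\}}{|\mathsf C_i|},\qquad\bar x_i=\sum_k\beta_{ik}x_k .
\]
Then $\sum_k\beta_{ik}=1$. Moreover $\sum_k|\nabla_i\beta_{ik}|\le C$, since moving $x_i$ affects the probabilities of boundedly many edges. The role of the stress will be played by the matrix
\begin{equation}\label{eq:sigma}
\sigma_i=\nabla_i\bar x_i=\beta_{ii}\Id+\sum_k(x_k-x_i)\otimes\nabla_i\beta_{ik},\qquad|\sigma_i|\le C\kappa_i .
\end{equation}

\subsection{Local equilibrium}

\begin{lem}\label{lem:one}
Let $A$ be a random matrix field and $a\ge0$ a random scalar field, both vanishing outside $LU\cap\{w<K\}$. Assume that, uniformly in $\omega$, they are bounded by a constant and Lipschitz in $x$ with constant $o(1)$. Then, for every $r\in[0,\rcp)$,
\begin{gather}
L^{-d}\,\E\Big|\sum_{i:\,\kappa_i\le m}\tr\big(A(x_i)\sigma_i\big)-\int w\tr A\,dx\Big|\to0,\label{eq:one1}\\
L^{-d}\,\E\Big(\sum_ia(x_i)\big(w(x_i)-P(r)\big)-r\int a\,\big(w-P(r)\big)\,dx\Big)_-\to0.\label{eq:one2}
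\end{gather}
\end{lem}

\begin{proof}
By \eqref{eq:tail}, the spheres with $k<\kappa_i\le m$ contribute at most $Ck2^{-k}+o(1)$ to \eqref{eq:one1}. Let $\rho_R(x)$ and $\sigma_R^k(x)$ be the sums of $R^{-d}$ and of $R^{-d}\sigma_i\one\{\kappa_i\le k\}$ over $x_i\in x+[0,R]^d$. Since $A$, $a$ and $w$ vary slowly, it suffices to show that
\begin{equation}\label{eq:blocks}
\Big\langle\one\{w<K\}\Big(|\sigma^k_R-w\,\Id|+\big((w-P(r))(\rho_R-r)\big)_-\Big)\Big\rangle\to0
\end{equation}
as $L\to\infty$, $R\to\infty$ and $k\to\infty$, in this order.

Choose $x$ uniformly in $LU$. The space of packings is vaguely compact, so $(n(x),v(x),\omega-x)$ has subsequential limits in law $(n,v,\omega)$. By \eqref{eq:lip}, they are invariant under translations of $\omega$.

Let $F(y,\eta)$ be bounded and continuous, vanish for $y\notin B_{R'}$, and depend only on $\eta\cap B_{R'}$. Let $g$ be a Lipschitz function of $(n(x),v(x))$, evaluated in $\eta$. We integrate
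\[
g\,F(y-x,\eta-x)\,\phi_\ell(x-b)\,\big(u(\eta\cup y)^2-u(\eta\cup b)^2\big)
\]
over $\eta$ and over free $y,b$ with $|b-x|>R'+1$. By the Cauchy--Schwarz inequality and \eqref{eq:long}, the average over $x$ tends to zero. We apply \eqref{eq:mecke} to each of the two terms, recalling that one sphere changes $n,v$ by $O(\ell^{-d})$. In the limit we obtain
\[
E\Big[g(n,v)\Big(v\sum_{y\in\omega}F(y,\omega\setminus y)-n\int_{y\text{ free for }\omega}F(y,\omega)\,dy\Big)\Big]=0 .
\]
Thus, given $(n,v)$ with $v>0$, the law of $\omega$ is a translation invariant Gibbs state with activity $z=n/v$ (cf.\ Appendix \ref{app:gibbs}). If $z\le z_*$, we apply Lemma \ref{lem:virial} to its ergodic components. By the ergodic theorem and \eqref{eq:cayley}, as $R\to\infty$,
\[
\sigma_R^k\to p(z)\Id+O(k2^{-k}),\qquad\rho_R\to\rho_\infty\quad\text{with }P(\rho_\infty)=p(z).
\]
In particular $(p(z)-P(r))(\rho_\infty-r)\ge0$.

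The functions $\sigma_R^k$ and $\rho_R$ are bounded, and they are continuous almost everywhere with respect to every Gibbs state. On $\{w<K\}$ we have $w=p(n/v)$, and $\one\{w<K\}$ is bounded by a continuous function of $(n,v)$ supported in $\{n\le z_*v\}$. This proves \eqref{eq:blocks}.
\end{proof}

\subsection{Darcy's law}

We define the velocities $j_i=-L\nabla_i\log f_{L^2t}(\omega)$. By Lemma \ref{lem:entropy},
\begin{equation}\label{eq:j}
L^{-d}\,\E\sum_i|j_i|^2\le C.
\end{equation}

\begin{prop}\label{prop:darcy}
Let $\theta:\R\to[0,1]$ be smooth with $\theta=0$ on $[K-1,\infty)$, and put $\Theta(s)=\int_0^s\theta$. Let $V\in C_c^\infty(U;\R^d)$, and let $\Psi=\Psi_L(t,\omega)$ satisfy $|\Psi|\le C$ and $|\nabla_i\Psi|\le CL^{-d}$. Then
\[
L^{-d}\,\E\,\Psi\Big(\sum_i\theta(w(x_i))\,V(x_i/L)\cdot j_i-\int\Theta(w(x))\,(\dv V)(x/L)\,dx\Big)\to0 .
\]
\end{prop}

\begin{proof}
Thermal fluctuations make $\nabla w$ much larger than $1/L$, so we cannot use $\theta(w)$ directly as a cutoff. We first remove these fluctuations by soft thresholding (cf.\ \cite{DJ94}). Let $\alpha>0$ be small. Constants $C$ do not depend on $\alpha$, and $o(1)$ refers to $L\to\infty$ with $\alpha$ fixed.

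\textbf{Step 1:} A regular version of $w$

Let $s_\nu=2^{-\nu}\alpha L$ for $0\le\nu\le\nu_*$, where $s_{\nu_*}\in[1,2)$. Put $w_\nu=w*\phi_{s_\nu}$ and $r_\nu=(s_\nu/L)^{1/4}+4m^{-2}$. With $S_r(a)=\operatorname{sgn}(a)(|a|-r)_+$ we define
\[
\tilde w=w_0+\sum_{\nu<\nu_*}S_{r_\nu}(w_{\nu+1}-w_\nu).
\]
By \eqref{eq:lip} we have the deterministic bounds
\begin{equation}\label{eq:tw}
|\tilde w-w|\le C\alpha^{1/4}+o(1),\qquad|\nabla\tilde w|+|\nabla_i\tilde w|\le C\ell^{-1}\log L .
\end{equation}
Let $H_\nu=\{x:|w_{\nu+1}-w_\nu|(x)\ge r_\nu/2\}$ and $G=\sum_\nu(L/s_\nu)\one_{H_\nu}$. The difference $w_{\nu+1}-w_\nu$ is an average of increments of $w$ over distances at most $2s_\nu$, and $r_\nu/2-m^{-2}\ge r_\nu/4$. Hence Proposition \ref{prop:two}, with the inequalities of Jensen and Chebyshev, gives
\begin{equation}\label{eq:G}
\av{\one_{H_\nu}}\le C(s_\nu/L)^{3/2}+\ve s_\nu/L,\qquad\av G\le C\alpha^{1/2}+o(1).
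\end{equation}
Since $\nabla w_0(x)=\int(w(x-h)-w(x))\nabla\phi_{s_0}(h)\,dh$, the same proposition gives
\begin{equation}\label{eq:w0}
\av{L|\nabla w_0|}\le C+o(1).
\end{equation}

If $x\notin H_\nu$, then by \eqref{eq:lip} the $\nu$-th term of $\tilde w$ vanishes on $B(x,3m)$, also for all nearby packings. Moreover $|\nabla w_\nu|\le C/s_\nu$ and $|\nabla_iw_\nu|\le Cs_\nu^{-d}$. Let $G_i$ be the mean of $G$ over $B(x_i,\frac12)$. Since $d\ge2$, we conclude that
\begin{equation}\label{eq:Gi}
L|\nabla(\tilde w-w_0)|+L|\nabla_i\tilde w|\le CG_i+o(1)\quad\text{on }B(x_i,2m).
\end{equation}

Let $\sum^*$ denote the sum over those $i$ with $x_i\in LU$, $w(x_i)<K$ and $\kappa_i\le m$. In the $\nu$-th term of $G_i$ we use $\kappa_i\le k_\nu+(\kappa_i-k_\nu)_+$ with $k_\nu=\lceil2\log_2(L/s_\nu)\rceil$. By \eqref{eq:tail} and \eqref{eq:G},
\begin{equation}\label{eq:kG}
L^{-d}\,\E\sum\nolimits^*\kappa_iG_i\le C\sum_\nu\frac L{s_\nu}\Big(k_\nu\av{\one_{H_\nu}}+2^{-k_\nu}+\frac\ve L\Big)\le C\alpha^{1/4}+o(1).
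\end{equation}

\textbf{Step 2:} Integration by parts

Let $\varphi(x)=\theta(\tilde w(x))V(x/L)$ and
\[
b_i=E'\Big[\frac{\one\{|\mathsf C_i|\le m\}}{|\mathsf C_i|}\sum_{x_k\in\mathsf C_i}\varphi(x_k)\Big].
\]
The vector field $b=(b_i)$ on $\Omega_N$ is bounded and has bounded derivatives. If $|x_i-x_k|\le1+\delta/2$, then $\mathsf C_i=\mathsf C_k$ and so $b_i=b_k$. Let $g$ be a smooth function which vanishes near $1$ and equals $1$ on $[1+\delta/2,\infty)$. The cutoff $\prod_{i<k}g(|x_i-x_k|)$ then has zero derivative along $b$. We insert it, integrate by parts, and let $g\uparrow\one_{(1,\infty)}$. Since $f_{L^2t}\in W^{1,1}$ for a.e.\ $t$, this yields
\begin{equation}\label{eq:ibp}
L^{-d}\,\E\,\Psi\sum_ib_i\cdot j_i=L^{1-d}\,\E\,\Psi\sum_i\nabla_i\cdot b_i+O(L^{1-d}).
\end{equation}
The error term comes from $\nabla_i\Psi$.

By \eqref{eq:tw} and the smallness of $\alpha$, both $b_i$ and $\nabla_ib_i$ vanish unless $x_i\in LU$ and $w(x_i)<K$. In all cases $|\nabla_ib_i|\le C$. By \eqref{eq:tail}, the spheres with $\kappa_i>m$ therefore contribute at most $\ve$ to the right side of \eqref{eq:ibp}.

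If $\kappa_i\le m$, then $b_i=\sum_k\beta_{ik}\varphi(x_k)$, and almost surely
\[
\nabla_ib_i=\beta_{ii}\nabla\varphi(x_i)+\sum_k\big(\varphi(x_k)-\varphi(x_i)\big)\otimes\nabla_i\beta_{ik}+\sum_k\beta_{ik}(\nabla_i\varphi)(x_k).
\]
The last sum accounts for the dependence of $\varphi$ on the packing. Put
\[
A=\theta(\tilde w)\,(\nabla V)(\cdot/L)+\theta'(\tilde w)\,V(\cdot/L)\otimes L\nabla w_0 .
\]
This field is bounded by $C/\alpha$, has Lipschitz constant $o(1/m)$, and vanishes outside $LU\cap\{w<K\}$. By \eqref{eq:Gi} we have $|L\nabla\varphi-A(x_i)|+L|\nabla_i\varphi|\le CG_i+o(1)$ on $B(x_i,2m)$. Comparing with \eqref{eq:sigma}, we find
\[
\big|L\nabla_i\cdot b_i-\tr\big(A(x_i)\sigma_i\big)\big|\le\kappa_i\big(CG_i+o(1)\big).
\]
Now \eqref{eq:tail}, \eqref{eq:kG} and \eqref{eq:one1} turn \eqref{eq:ibp} into
\begin{equation}\label{eq:almost}
L^{-d}\,\E\,\Psi\sum_ib_i\cdot j_i=L^{-d}\,\E\,\Psi\int w\tr A\,dx+O(\alpha^{1/4})+o(1).
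\end{equation}

\textbf{Step 3:} $\alpha\to0$

By \eqref{eq:w0} we have $\av{|A|}\le C+o(1)$, and we also have $|\tr A-L\dv\varphi|\le CG$. Up to an error $O(\alpha^{1/4})+o(1)$, we may therefore replace the integral in \eqref{eq:almost} by
\[
\int\tilde w\,L\dv\varphi\,dx=\int\Theta(\tilde w(x))\,(\dv V)(x/L)\,dx,
\]
and then replace $\Theta(\tilde w)$ by $\Theta(w)$. On the left side of \eqref{eq:almost} we have $|b_i-\theta(w(x_i))V(x_i/L)|\le C\alpha^{1/4}+o(1)$, except for the spheres counted in \eqref{eq:tail} with $k=m+1$. We conclude by \eqref{eq:j} and the Cauchy--Schwarz inequality, letting $L\to\infty$ and then $\alpha\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}\label{sec:proof}}

\begin{proof}
\textbf{Step 1:} Compactness

We now let $K$ run through the positive integers, and we define
\[
\rho^L(x)=\sum_i\phi(Lx-x_i),\qquad j^L(x)=\sum_i\phi(Lx-x_i)\,j_i,\qquad w_K^L(x)=w(Lx).
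\]
Then $0\le\rho^L\le C$ and $\int\rho^L=1$, and $\E\|j^L\|_2^2\le C$ by \eqref{eq:j}. By Proposition \ref{prop:two},
\[
\limsup_{L\to\infty}\E\|w_K^L-w_K^L*\phi_\alpha\|^2_{L^2(U)}\le C\alpha^2,
\]
so $w_K^L$ is tight in $L^2_{\mathrm{loc}}$. Along a subsequence, $(t,\rho^L,j^L,(w_K^L)_K)$ converges in law to some $(t,\rho,j,(w_K)_K)$, where $\rho^L$ and $j^L$ carry the weak topology of $L^2$. By \cite{J97} we may realize this convergence almost surely. There is a random function $q:\R^d\to[0,\infty]$ with $w_K=q\wedge K$ for all $K$.

\textbf{Step 2:} The current and the equation of state

By \eqref{eq:lip}, Proposition \ref{prop:darcy} applies when $\Psi$ is a $C_b^1$ function of $t$ and of finitely many integrals of $\rho^L$ and of the $w_K^L$ against test functions. The bound \eqref{eq:j} provides uniform integrability. With $\bar j=E[j\,|\,t,\rho,q]$ we obtain, almost surely, $\nabla\Theta(q)=-\theta(q)\bar j$ in the sense of distributions. Letting $\theta$ approximate indicator functions gives
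\[
\nabla(q\wedge K)=-\one\{q<K\}\,\bar j\quad\text{for all }K.
\]
From \eqref{eq:nv} and $p(z)\le z$ we get $w\wedge1\le Cn$. Hence $\int q\wedge1\,dx\le C$, and $(q\wedge K-1)_+$ vanishes outside a set of measure $C$. By the Faber--Krahn inequality its $L^2$ norm is at most $C\|\bar j\|_2$, with $C$ independent of $K$. Thus $q$ is finite almost everywhere, and
\[
\bar j=-\nabla q,\qquad E\|q\|_{H^1}^2<\infty .
\]
Next we apply \eqref{eq:one2} with $a=\psi(\cdot/L)\theta(w)$, where $0\le\psi\in C_c^\infty$. It follows that, almost surely and almost everywhere,
\[
(q-P(r))(\rho-r)\ge0\quad\text{for all }r\in[0,\rcp).
\]
Since $P$ is continuous and unbounded with $P(0)=0$, and $0\le q<\infty$, this implies $\rho<\rcp$ and $q=P(\rho)$.

\textbf{Step 3:} Evolution of moments

Let $\psi\in C_c^\infty(\R^d)$, let $F(a)=a$ or $F(a)=a^2$, and put $g=F(N^{-1}\sum_i\psi(x_i/L))$. We use $\int g(f_{L^2t}-f_0)\,d\lambda=-\int_0^{L^2t}\cE(f_s,g)\,ds$. By \eqref{eq:cs} and Lemma \ref{lem:entropy}, the jumps contribute at most
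\[
C\gamma L^{-d-1}\int_0^{L^2T}\big(N\cJ(\sqrt{f_s})\big)^{1/2}ds\le C\sqrt\gamma\to0 .
\]
The Brownian part is linear in the $j_i$. Let $E_t$ be the conditional expectation given $t$ in the limit, and let $(\cdot,\cdot)$ be the inner product of $L^2(\R^d)$. By Step 2, for every $t\in[0,T]$,
\begin{equation}\label{eq:moments}
\lim_LE\,F\Big(\int\psi\,d\pi_t\Big)=F\big((\rho_0,\psi)\big)-\int_0^tE_s\Big[F'\big((\rho,\psi)\big)\,(\nabla P(\rho),\nabla\psi)\Big]ds .
\end{equation}
For a.e.\ $t$ the left side equals $E_tF((\rho,\psi))$.

\textbf{Step 4:} Concentration and uniqueness

Put $\hat\rho=\rho-E_t\rho$ and $\hat q=P(\rho)-E_tP(\rho)$. The two cases of \eqref{eq:moments} give, for a.e.\ $t$,
\[
E_t(\hat\rho,\psi)^2=-2\int_0^tE_s\big[(\hat\rho,\psi)(\nabla\hat q,\nabla\psi)\big]ds .
\]
Let $0<\mu\le1$ and $R_\mu=(\mu-\Delta)^{-1}$. We sum over test functions forming an orthonormal basis of $H^1$ for the norm $(\mu\|\psi\|_2^2+\|\nabla\psi\|_2^2)^{1/2}$. This yields
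\[
E_t(\hat\rho,R_1\hat\rho)\le E_t(\hat\rho,R_\mu\hat\rho)=-2\int_0^tE_s(\hat q,\hat\rho)\,ds+2\int_0^tE_s(\hat q,\mu R_\mu\hat\rho)\,ds .
\]
The covariance $E_s(\hat q,\hat\rho)$ is nonnegative because $P$ is nondecreasing. The contractions $\mu R_\mu$ converge strongly to zero in $L^2$ as $\mu\to0$, so the last term vanishes by dominated convergence. Hence $\hat\rho=0$, that is, $\rho=\rho_t$ is a deterministic function of $t$.

By \eqref{eq:moments}, a version of $\rho$ is a weak solution in the sense of Definition \ref{def:weak}. The same computation, with $\hat\rho$ and $\hat q$ the differences of two weak solutions and of their pressures, proves uniqueness. The right side of \eqref{eq:moments} is continuous in $t$. Thus, for every $t$, the first two moments of $\int\psi\,d\pi_t$ converge to $(\rho_t,\psi)$ and $(\rho_t,\psi)^2$. By uniqueness this holds along the full sequence. The moment bound in Lemma \ref{lem:entropy} extends the convergence to bounded continuous $\psi$.
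\end{proof}

\appendix

\section{Pressure and stress in equilibrium\label{app:gibbs}}

The limit defining $p(z)$ exists, and it has the same value along the dilates of any parallelepiped \cite[Chapter 3]{Ru69}. The next lemma is classical (cf.\ \cite{G67,Ru69}). We include the short proof.

\begin{lem}\label{lem:P}
The function $p$ is increasing, unbounded and $1$-Lipschitz, with $p(0)=0$. The function $\mu\mapsto p(e^\mu)$ is strictly convex, and its subgradients fill $(0,\rcp)$. Consequently $P$ is a continuous, nondecreasing map of $[0,\rcp)$ onto $[0,\infty)$.
\end{lem}

\begin{proof}
By \eqref{eq:mecke} we have $0\le\partial_z\log Z\le|\Lambda|$. The first two derivatives of $\log Z(\Lambda,e^\mu)$ in $\mu$ are the mean and the variance of the number of spheres. Hence $p(e^\mu)$ is convex, with slopes in $[0,e^\mu\wedge\rcp]$.

Condition on the spheres outside the balls $B(y,\frac14)\subset\Lambda$, $y\in5\Z^d$. The occupation numbers of these balls become independent Bernoulli variables. The parameter at $y$ is $z|B_{1/4}|/(1+z|B_{1/4}|)$ if no other sphere lies in $B(y,2)$, and this has probability at least $e^{-z|B_2|}$. Thus the variance is at least $c|\Lambda|$, locally uniformly in $\mu$, which gives strict convexity.

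Finally, let $r<\rcp$. Small independent displacements of a packing of density $r$ with minimal distance larger than $1$ show that $p(e^\mu)\ge r\mu-C_r$. Hence the slopes tend to $\rcp$ as $\mu\to\infty$.
\end{proof}

A random packing is a \emph{Gibbs state} with activity $z$ if
\[
E\sum_{y\in\omega}F(y,\omega\setminus y)=z\,E\int_{y\text{ free for }\omega}F(y,\omega)\,dy\quad\text{for all }F\ge0 .
\]
Its $k$-point correlation function is then at most $z^k$. By \cite{NZ79}, the definition is equivalent to the DLR equations: given the spheres outside a bounded set $\Lambda$, those in $\Lambda$ have a law proportional to $z^{|\omega|}\lambda$, restricted to compatible packings. The ergodic components of a translation invariant Gibbs state are Gibbs states with the same activity \cite{Pr76}. We need the following form of the virial theorem. For other versions see \cite{P75,U00}.

\begin{lem}\label{lem:virial}
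Consider a translation invariant Gibbs state with activity $z\le z_*$ and intensity $\rho$. Then $P(\rho)=p(z)$ and
\[
E\sum_{x_i\in[0,1]^d}\sigma_i=p(z)\,\Id .
\]
\end{lem}

\begin{proof}
The case $z=0$ is trivial. Let $\Lambda$ be a large cube, and let $\Lambda^-$ and $\Lambda^+$ arise by moving its faces inwards and outwards by $1$. By the DLR equations, the restriction $\omega_\Lambda$ has a density with respect to $\lambda$ bounded by
\begin{equation}\label{eq:dens}
z^{|\omega_\Lambda|}/Z(\Lambda^-,z).
\end{equation}
Hence $E(z'/z)^{|\omega_\Lambda|}\le Z(\Lambda,z')/Z(\Lambda^-,z)$ for all $z'>0$. Jensen's inequality gives $\rho\log(z'/z)\le p(z')-p(z)$, that is, $P(\rho)=p(z)$.

Fix a matrix $A$. Let $k$ be a large integer and $t=2^{-k/2}$. For finite sets with mutual distances at least $\frac12$ we define
\[
\psi_i=E'\Big[\frac{\one\{|\mathsf C_i|\le k\}}{|\mathsf C_i|}\sum_{y\in\mathsf C_i}(y-x_i)\Big],\qquad\Phi_i=x_i+tA(x_i+\psi_i).
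\]
The function $\psi_i$ depends on at most $Ck^d$ points, and it is bounded by $Ck$ together with its first derivatives. Let $\mathcal S$ be the set of packings in $\Lambda$, with distances larger than $1$, whose clusters have at most $k$ points. On $\mathcal S$ we have $x_i+\psi_i=\bar x_i$. For large $k$, the map $\Phi$ has the following three properties on $\mathcal S$.

First, it produces packings in $(\Id+tA)\Lambda^+$. Indeed, distances at most $1+\delta/2$ are preserved, since then $\bar x_i$ takes the same value at both points. All other distances change by a factor $1+O(tk)$.

Second, it is injective on labelled packings. If $\Phi(\mathbf x)=\Phi(\mathbf y)$, then
\[
\max_i|x_i-y_i|\le Ct\max_i|\psi_i(\mathbf x)-\psi_i(\mathbf y)|\le Ctk\le\tfrac14 .
\]
Along the segment from $\mathbf x$ to $\mathbf y$ all distances are therefore at least $\frac12$. So the middle expression is at most $Ctk^{d+1}\max_i|x_i-y_i|$, which forces $\mathbf x=\mathbf y$.

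Third, its derivative is almost everywhere block diagonal, with one block for each cluster. Hence
\[
\log\det\nabla\Phi=t\sum_i\tr(A\sigma_i)+O(t^2k^C|\Lambda|).
\]

We split $\omega_\Lambda=\omega'\cup\omega''$, where $\omega'\in\mathcal S$ is the union of the clusters of $\omega_\Lambda$ with at most $k$ points. By \eqref{eq:cayley}, $E|\omega''|\le C2^{-k}|\Lambda|$. We use \eqref{eq:dens}, drop all constraints involving $\omega''$, and change variables by $\Phi$. This gives
\[
E\big[\det\nabla\Phi(\omega')\,2^{-k|\omega''|}\big]\le\frac{Z((\Id+tA)\Lambda^+,z)}{Z(\Lambda^-,z)}\,\exp\big(z2^{-k}|\Lambda|\big).
\]
We apply Jensen's inequality, divide by $t|\Lambda|$ and let $\Lambda\uparrow\R^d$. The result is
\[
E\sum_{x_i\in[0,1]^d,\ \kappa_i\le k}\tr(A\sigma_i)\le p(z)\,\frac{\det(\Id+tA)-1}t+Ck^C2^{-k/2}.
\]
Letting $k\to\infty$ and using \eqref{eq:cayley} and \eqref{eq:sigma}, we get $E\sum_{x_i\in[0,1]^d}\tr(A\sigma_i)\le p(z)\tr A$. Replacing $A$ by $-A$ gives equality.
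\end{proof}

\section{Long jumps\label{app:jumps}}

\begin{lem}\label{lem:long}
For $R\ge10$ we have $\iint_{|a-b|\le R}J(a,b)\,da\,db\le CR^C\cJ(u)$, with $C=C(d)$.
\end{lem}

\begin{proof}
Let $a,b$ be free for $\eta$ with $10<|a-b|\le R$. We divide $[a,b]$ into $r=\lfloor|a-b|/4\rfloor$ equal parts, whose length lies in $[4,6)$. For $0<k<r$ choose $\xi_k$ uniformly within distance $\frac12$ of the $k$-th division point. If $\xi_k$ is free for $\eta$, put $y_k=\xi_k$. Otherwise let $y_k$ be the nearest point of $\eta$, and call $k$ marked. We also put $y_0=a$ and $y_r=b$, and mark $0$ and $r$. The $y_k$ have mutual distances larger than $1$, and $|y_{k+1}-y_k|\le9$.

Let $\eta^+=\eta\cup\{a,b\}$. For consecutive marked indices $k'<k''$ put $\eta'=\eta^+\setminus\{y_{k'},y_{k''}\}$. The sets $\eta'\cup y_k$, $k'\le k\le k''$, belong to $\Omega_N$ and lead from $\eta^+\setminus y_{k''}$ to $\eta^+\setminus y_{k'}$. Together these sequences lead from $\eta\cup a$ to $\eta\cup b$. Hence
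\[
\big(u(\eta\cup a)-u(\eta\cup b)\big)^2\le r\sum_{k=0}^{r-1}\big(u(\eta'\cup y_k)-u(\eta'\cup y_{k+1})\big)^2,
\]
where $\eta'$ corresponds to the marked indices with $k'\le k<k''$.

We fix $r,k,k',k''$ and integrate the corresponding term over $\eta$, $a$, $b$ and the $\xi$'s. By \eqref{eq:mecke}, those of $y_{k'},y_{k''}$ which belong to $\eta$ become Lebesgue variables. By \eqref{eq:mecke} read backwards, those of $a,b$ which belong to $\eta'$ are absorbed into $d\lambda(\eta')$. Each of them costs a factor $CR^d$, the maximal number of spheres within distance $2R$ of $y_k$. Apart from $y_k$ and $y_{k+1}$, at most two Lebesgue variables remain, and they range over $B(y_k,2R)$. The unused $\xi$'s integrate to one. Thus each term is at most $CR^C\cJ(u)$, and there are at most $R^4$ terms.
\end{proof}

\section{Opening a cavity\label{app:cavity}}

Let $\delta$, $k_0$ and $M=60k_0/\delta$ be as in Section \ref{sec:reg}. Let $\Gamma$ be the union of the edges of a translate of $M\Z^d$. For $\eta=\{x_i\}\in\Omega_{N-1}$ and $y\in\Gamma$, we call $(\eta,y)$ \emph{regular} if every cluster of $\eta$ meeting $B(y,2M)$ has fewer than $k_0$ points. This holds on every edge with a good endpoint.

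\begin{lem}\label{lem:cavity}
For regular $(\eta,y)$ there are vectors $D_i(y)$ such that the sets $\eta^{y,t}=\{x_i+tD_i(y)\}$ have the following properties.
\begin{enumerate}
\item[(i)] $\eta^{y,t}\in\Omega_{N-1}$ for $t\in[0,1]$, and every point of $B(y,1)$ is free for $\eta^{y,1}$.
\item[(ii)] $|D_i|\le4$, and $D_i(y)=0$ unless $x_i\in B(y,2M)$. The functions $y\mapsto D_i(y)$ belong to a fixed countable family, and they are $C$-Lipschitz along regular paths in $\Gamma$.
\item[(iii)] For fixed $y$ and $t$, the image of $\lambda$, restricted to regular $\eta$, under $\eta\mapsto\eta^{y,t}$ is at most $C\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that the lattice is $M\Z^d$. Let $\tau=3/M$, so that $\tau k_0=\delta/20$. Choose $a>0$ such that $M/a$ is an integer and $a\sqrt d\le\tau/20$. Let $\hat x_i$ be the point of $a(\Z+\frac12)^d$ nearest to $x_i$, with ties broken by a fixed rule. Since $d\ge2$, its distance to $\Gamma$ is at least $a/2$. Let $c_i$ be the lexicographically first rounded point in the cluster of $x_i$.

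Take a Lipschitz function $g:\R^d\to[0,1]$ equal to $1$ on $B_{5M/4}$ and to $0$ outside $B_{3M/2}$. We define
\[
h(x)=(3-\tau|x|)_+\frac x{|x|},\qquad D_i(y)=h(\hat x_i-y)+2\tau\,g(c_i-y)\,(\hat x_i-c_i).
\]
The first term pushes the spheres away from $y$, and the second dilates each cluster. If either term is nonzero, the cluster of $x_i$ meets $B(y,2M)$. Then $|\hat x_i-c_i|\le2k_0$, so the second term has size at most $4\tau k_0$. If the first term is nonzero, then $g(c_i-y)=1$. These observations and $|\hat x_i-y|\ge a/2$ give (ii).

For (i), let $X=x_i-x_k$, $\hat X=\hat x_i-\hat x_k$ and $H=h(\hat x_i-y)-h(\hat x_k-y)$. The field $h(x)+\tau x$ is the gradient of a convex function, so $H\cdot\hat X\ge-\tau|\hat X|^2$. Since $|H|\le6$, $|X-\hat X|\le\tau/20$ and $|X|>1$, we get
\[
H\cdot X\ge-\tfrac32\tau|X|^2,\qquad2\tau\hat X\cdot X\ge\tfrac32\tau|X|^2 .
\]
If $x_i,x_k$ lie in the same cluster, then $H=0$ or $g(c_i-y)=1$. In both cases $(D_i-D_k)\cdot X\ge0$, so their distance does not decrease. If they lie in different clusters, then $|X|\ge1+\delta$ and
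\[
(D_i-D_k)\cdot X\ge-10\tau k_0|X|^2=-\tfrac\delta2|X|^2.
\]
Their distance thus remains at least $(1+\delta)(1-\delta/2)>1$. Finally $|x+h(x)|\ge3$ for $x\ne0$, so $|x_i+D_i(y)-y|\ge3-\tau/20-4\tau k_0>2$. This proves (i).

For (iii), we sort the regular $\eta$ according to the set of pairs $(\hat x_i,D_i(y))$ with $D_i(y)\ne0$. There are boundedly many classes. Within one class the map translates boundedly many spheres by fixed vectors, and these spheres can be identified in the image in boundedly many ways. This proves (iii).
\end{proof}

\end{document}
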